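\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Landau damping in 2D without neutrality]{Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D without neutrality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonlinear Landau damping for the unscreened Vlasov--Poisson system on $\R^2\times\R^2$ near smooth Penrose-stable equilibria with a $|v|^{-3}$ tail. The perturbations are small, localized and of class $C^{1,\alpha}$, and their total charge $Q$ need not vanish. If $Q\ne0$, the electric field has an explicit oscillating profile of size $t^{-1}$. In this case scattering to free transport fails, and is restored by an explicit time-periodic correction. If $Q=0$, the field decays at the sharp rate $\la t,x\ra^{-2}$ and the solution scatters at the rate $t^{-1+}$. This extends a theorem of Ionescu and Nguyen, which concerns neutral $C^3$ perturbations of the Poisson equilibrium.
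\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The stability problem}
Let $M(v)$ be a homogeneous equilibrium of unit mass on $\R^2$. A distribution $M+f$ solves the Vlasov--Poisson system when
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_v(M+f)=0,\qquad
E=\nabla_x\Delta_x^{-1}\rho,\qquad \rho=\int_{\R^2}f\,dv .
\end{equation}
The field equation means that $\dv E=\rho$, $\operatorname{curl}E=0$, and $E\to0$ as $|x|\to\infty$. The model case is the Poisson equilibrium
\[
\mu(v)=\frac1{2\pi}\la v\ra^{-3},\qquad \widehat\mu(\xi)=e^{-|\xi|}.
\]
Near $\mu$, the linearized density is governed by the propagators $e^{\pm it-t|\nabla|}$. An initial perturbation $f_0$ with total charge
\[
Q:=\iint f_0\,dx\,dv
\]
therefore creates a field of size $|Q|\la t,x\ra^{-1}$. This field has infinite energy and is not integrable in time. We show that it nevertheless describes the nonlinear solution, and we determine its effect on the particles.

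\subsection{Previous work}
On the torus, nonlinear Landau damping is due to Mouhot--Villani \cite{MV}. For screened interactions in the whole space it was proved by Bedrossian--Masmoudi--Mouhot \cite{BMM1} and Han-Kwan--Nguyen--Rousset \cite{HNR1}. Huang--Nguyen--Xu \cite{HNX1,HNX2} obtained sharp rates in H\"older spaces and reached dimension two. For the unscreened problem, the linear theory covers many equilibria \cite{BMM2,HNR2,IPWW2,LNX}.

The nonlinear unscreened results known to us all concern the Poisson equilibrium. The three-dimensional case was settled by Ionescu--Pausader--Wang--Widmayer \cite{IPWW1}, and Nguyen--Wei--Zhang \cite{NWZ} found a second proof for neutral data.

The closest work is that of Ionescu--Nguyen \cite{IN} in two dimensions. Let $\kappa_0=10^{-4}$. They assume that $M=\mu$, that $Q=0$, and that $f_0$ is small in $C^3$ with weight $\la x,v\ra^{3+20\kappa_0}\la v\ra^{3+\kappa_0}$. They obtain $|E|\lesssim\la t\ra^{50\kappa_0}\la t,x\ra^{-2}$, bounds on derivatives, and scattering to free transport at the rate $\la t\ra^{-1/2-\kappa_0}$. They point out that their estimates depend essentially on neutrality.

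\subsection{Main result}
We consider real $M\in C^\infty(\R^2)$ such that, for all multi-indices $\gamma$,
\begin{equation}\label{H1}
|\partial^\gamma(M-\mu)(v)|\le C_\gamma\la v\ra^{-4-|\gamma|},\qquad
\int(M-\mu)\,dv=0,\qquad\int v\,(M-\mu)\,dv=0 .
\end{equation}
We also impose the stability condition of Penrose \cite{Pe}:
\begin{equation}\label{H2}
k(\zeta,\theta):=\int_0^\infty s\widehat M(s\theta)e^{-\zeta s}\,ds\notin(-\infty,0]
\qquad\text{for }\Re\zeta\ge0,\ \theta\in\mathbb S^1.
\end{equation}
Fix exponents
\begin{equation}\label{par}
0<\alpha<1,\qquad0<\kappa\le\alpha/100,\qquad0<\beta\le\kappa^2/100 .
\end{equation}
With $m(x,v):=\la x,v\ra^{-3-\kappa}\la v\ra^{-3}$, the size of the data is
\[
[f_0]:=\sup_{y\in\R^4}\frac1{m(y)}\Big(|f_0(y)|+|\nabla f_0(y)|
+\sup_{0<|h|\le1}\frac{|\nabla f_0(y+h)-\nabla f_0(y)|}{|h|^\alpha}\Big).
\]
We write
\[
\bar t:=1+t,\qquad r=r(t,x):=(\bar t^{\,2}+|x|^2)^{1/2},\qquad\Phi(t,x):=\bar t^{\,\beta}r^{-2+\beta},
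\]
and
\[
\cE(t,x):=e^{-t|\nabla|}\nabla\Delta^{-1}\mu(x)=\frac{x}{2\pi r(r+\bar t)},\qquad\cE_0:=\cE(0,\cdot).
\]
Finally, let $\mathbf q:=\iint xf_0\,dx\,dv$ and $\mathbf p:=\iint vf_0\,dx\,dv$.

\begin{theorem}[Global existence, decay, and modified scattering]\label{main}
Assume \eqref{H1}--\eqref{par}. There is $\epsilon_0>0$ with the following property. If $f_0$ is real and $[f_0]\le\epsilon_0$, then \eqref{VP} has a unique global $C^1$ solution with $f(0)=f_0$ such that $E$ and $\nabla_xE$ are continuous and $\la x\ra|E|+|\nabla_xE|$ is bounded on finite time intervals. Moreover:
\begin{itemize}
\item \textbf{Electric-field decay.} We have
\begin{equation}\label{m1}
E=Q\cos(t)\,\cE+\Re(e^{it}B),\qquad|B|+\bar t\,|\nabla_{t,x}B|\lesssim[f_0]\Phi .
\end{equation}
If $Q=0$, then
\begin{equation}\label{m2}
\big|E+\big((\mathbf q\cos t+\mathbf p\sin t)\cdot\nabla_x\big)\cE\big|\lesssim[f_0]r^{-2-\beta},
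\end{equation}
and in particular $|E|\lesssim[f_0]\la t,x\ra^{-2}$.
\item \textbf{Modified scattering.} There is a Lipschitz function $f_\infty$ such that
\begin{equation}\label{m3}
\la v\ra^3\big|f(t,x,v)-f_\infty\big(x-tv+Q\sin(t)\,\cE_0(v),v\big)\big|\lesssim[f_0]\bar t^{\,-1+2\beta}.
\end{equation}
\item \textbf{Necessity of the correction.} If $Q\ne0$, then $f(t,x+tv,v)$ has no limit as $t\to\infty$, even in the sense of distributions.
\end{itemize}
\end{theorem}

Thus damping does not require neutrality, while scattering to free transport holds if and only if $Q=0$.

\begin{remark}[The equilibria]
Suppose $M$ has unit mass and $M-c\la v\ra^{-3}$ satisfies the derivative bounds in \eqref{H1} for some $c>0$. A common dilation of $x$ and $v$, followed by a Galilean boost, then gives \eqref{H1}.

Condition \eqref{H2} holds if $M$ is radial with $\partial_{|v|}M<0$ for $v\neq0$. Indeed, if $M_1$ is the one-dimensional marginal, then $k=\int-uM_1'(u)(\zeta^2+u^2)^{-1}du$ for $\Re\zeta>0$, which is positive or nonreal. On the boundary, $k(0)>0$ and $|\Im k(i\omega)|=\pi|M_1'(\omega)|$.

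So the theorem applies to $(1-c)(2\pi)^{-1}e^{-|v|^2/2}+c\mu$ for every $c\in(0,1]$. It also applies to nonradial and nonanalytic equilibria. The Maxwellian itself is not covered.
\end{remark}

\begin{remark}[Comparison with \cite{IN}]
The data of \cite{IN} are allowed, with $\alpha=0.99$ and $\kappa=20\kappa_0$. For these data, \eqref{m2} removes the factor $\la t\ra^{50\kappa_0}$, and shows that the resulting rate is optimal when $(\mathbf q,\mathbf p)\ne0$. The uniform scattering rate improves from $t^{-1/2-\kappa_0}$ to $t^{-1+2\beta}$. The time decay of the derivatives also improves; see Remark~\ref{higher}. We do not reprove the finer pointwise form of the scattering estimate given in \cite{IN}.
\end{remark}

\subsection{Main ideas of the proof}
Several tools come from earlier work.
The oscillatory representation of the field goes back to \cite{IPWW1}, and the reduction to three modified moments to \cite{NWZ,IN}.
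We straighten characteristics in the velocity variable as in \cite{HNR1}.
The use of $C^{1,\alpha}$ norms to avoid logarithmic losses follows \cite{HNX1,HNX2}.
The velocity gain along rays, the consistency argument for the fixed point, and the uniqueness argument are adapted from \cite{IN}.
The additional ingredients are the following.

\subsubsection{Characteristic estimates}
The field $\cE$ is homogeneous of degree $-1$ in $(\bar t,x)\in\R^3$. Hence $r\cE$ has bounded variation along every line, uniformly in the velocity. One integration by parts in time then shows that characteristics stay within bounded distance of free rays.

\subsubsection{Nonlinear moments}
We measure each ray by its distance $d$ to the origin of $\R^3$. Most quadratic terms are bounded by $\la v\ra^{-5}d^{-2}$, up to small losses. Their second moments are therefore integrals against $\la v\ra^{-3}dv$. This is the area measure on the hemisphere of ray directions, so these integrals are elementary. The top-order term allows no logarithmic loss and needs one more integration by parts.

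\subsubsection{General equilibria}
The dispersion functions of $M$ and $\mu$ both degenerate at low frequencies, but their quotient does not. This quotient is a causal multiplier that preserves our weights on each dyadic frequency block.

\subsection{Organization}
Section~\ref{s2} reduces the construction to two propositions. Section~\ref{s3} contains integral and kernel bounds, and Section~\ref{s4} treats the characteristics. The propositions are proved in Sections~\ref{s5} and~\ref{s6}, and the theorem in Section~\ref{s7}.

\section{Dynamics of the density and fixed-point setup}\label{s2}

From now on $\lambda:=\la v\ra$, and $\nabla$ means $\nabla_x$ on functions of $(t,x)$. Implicit constants depend only on $M,\alpha,\kappa,\beta$. Note that $r$ and $\Phi$ change by a bounded factor when $x$ moves by $O(\bar t)$.

\subsection{Characteristic flow}
A field $E=Q\cos(t)\cE+\Re(e^{it}B)$ is called \emph{$\epsilon$-admissible} if $|Q|\le\epsilon$ and $B:[0,\infty)\times\R^2\to\mathbb C^2$ is locally Lipschitz, curl-free, and satisfies
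\begin{gather}
|B|+\bar t\,|\nabla_{t,x}B|\le\epsilon\Phi,\qquad|\nabla B|\le\epsilon r^{-2-\kappa/2},\label{B1}\\
\bar t\,|\nabla B((t,x)+h)-\nabla B(t,x)|\le\epsilon(|h|/\bar t)^\alpha\Phi(t,x)
\qquad(h\in\R^3,\ |h|\le\bar t/2).\label{B2}
\end{gather}
In particular $|E|\lesssim\epsilon r^{-1}$ and $|\nabla E|\lesssim\epsilon r^{-2}$.

Given $(t,x,v)$, put $z:=x-\bar tv$. The free ray is
\[
\gamma(s):=x-(t-s)v=z+\bar sv,\qquad0\le s\le t .
\]
The characteristic is $X=\gamma+Y$, where
\begin{equation}\label{ode}
Y''(s)=E(s,X(s)),\qquad Y(t)=Y'(t)=0 .
\end{equation}
We set $W:=Y'(0)$. We write $L:=\nabla_v+\bar t\nabla_x$ for the derivative in $v$ at fixed $z$, so that $L\gamma(s)=\bar sI$.

\subsection{Moment quantities}
For an admissible $E$, the function
\begin{equation}\label{ff}
f:=F^0+M(v+W)-M(v),\qquad F^0:=f_0(X(0),v+W),
\end{equation}
solves the transport equation in \eqref{VP}. Following \cite{NWZ,IN}, we subtract the linear response:
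\begin{equation}\label{F}
F:=f+\nabla M(v)\cdot\int_0^tE(s,\gamma)\,ds
=F^0+\Gamma-\nabla M(v)\cdot\int_0^t[E(s,X)-E(s,\gamma)]\,ds,
\end{equation}
where $\Gamma:=M(v+W)-M(v)-\nabla M(v)\cdot W$. Then $(\partial_t+v\cdot\nabla_x)F=-E\cdot\nabla_vf$.

On bounded time intervals we have $\int_0^tr(s,\gamma)^{-1}ds\lesssim_t\lambda^{-1/2}$. Hence
\begin{equation}\label{dom}
|f|+|F|+|\nabla_{x,v}F|\lesssim_t\lambda^{-9/2}.
\end{equation}
So $R[b]:=\int b(v)F\,dv$ is continuous, and $C^1$ in $x$, whenever $|b|\lesssim\lambda^2$. If $b$ is affine, or smooth and compactly supported, then
\begin{equation}\label{mom}
\partial_tR[b]=-\dv R[vb]+E\cdot\int f\,\nabla b\,dv .
\end{equation}
Define $R=(R_0,R_1,R_2)$ by
\[
R_0:=R[1],\qquad R_1:=R[v],\qquad R_2:=R[v\otimes v]-E\otimes E+\tfrac12|E|^2I .
\]
Since $E$ is curl-free, \eqref{mom} gives, with $\rho=\int f\,dv$,
\begin{equation}\label{mom2}
\partial_tR_0=-\dv R_1,\qquad\partial_tR_1=-\dv R_2+(\rho-\dv E)E .
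\end{equation}
The initial values are $R_0(0)=\rho_0:=\int f_0\,dv$ and $R_1(0)=j_0:=\int vf_0\,dv$.

\subsection{Macroscopic density equation}
Define $\mathcal K$ by
\[
\widehat{\mathcal K\sigma}(t,\xi):=\int_0^t(t-s)\widehat M((t-s)\xi)\widehat\sigma(s,\xi)\,ds,
\]
and put
\[
D:=\partial_t+|\nabla|,\qquad\mathcal MR:=|\nabla|^2R_0-2|\nabla|\dv R_1+\dv^2R_2 .
\]
Integrating \eqref{F} in $v$, and using \eqref{mom2}, we find
\begin{equation}\label{V1}
\rho+\mathcal K\dv E=R_0,\qquad D^2R_0=\mathcal MR-\dv\big((\rho-\dv E)E\big).
\end{equation}
This leads us to associate with $R$ the solution $\sigma$ of
\begin{equation}\label{V2}
\sigma+\mathcal K\sigma=S,\qquad D^2S=\mathcal MR,\qquad S(0)=\rho_0,\quad\partial_tS(0)=-\dv j_0 .
\end{equation}
Our sources $R$ will be bounded in $L^2_x$. We read \eqref{V2} as a Volterra equation and an ODE for almost every frequency $\xi$.

\subsection{The main propositions}
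For functions on $[0,\infty)\times\R^2$, let $\|\psi\|_0:=\sup|\psi|/\Phi$ and
\begin{gather*}
\|\psi\|_\alpha:=\|\psi\|_0+\sup_{t,x,\ 0<|\eta|\le1}\frac{|\psi(t,x+\bar t\eta)-\psi(t,x)|}{|\eta|^\alpha\Phi(t,x)},\\
\|\psi\|_1:=\|\psi\|_0+\|\bar t\nabla\psi\|_0,\qquad
\|\psi\|_{1+\alpha}:=\|\psi\|_0+\|\bar t\nabla\psi\|_\alpha,\\
\|\psi\|_{\mathcal R}:=\|\psi\|_{1+\alpha}+\sup r^{2+\kappa}|\nabla\psi| .
\end{gather*}
In the neutral case we also use
\[
\|\psi\|_{\mathcal N}:=\sup\bar t^{\,-4}r^{2+\kappa}|\psi|
+\big\|\bar t^{\,\kappa/2}\big(\psi(t+\pi)-\psi(t)\big)\big\|_0 .
\]

\begin{proposition}[Moments]\label{pm}
Let $E$ be $\epsilon$-admissible, with $[f_0]\le\epsilon$ and $\epsilon$ sufficiently small. Then $\|R\|_{\mathcal R}\lesssim[f_0]+\epsilon^{1+\alpha}$. If $Q=0$, then also $\|R\|_{\mathcal N}\lesssim\epsilon$.
\end{proposition}

\begin{proposition}[Field]\label{pf}
Let $R$ be real and continuous, with $[f_0]+\|R\|_{\mathcal R}\le\epsilon'$. There is a $C^1$ amplitude $B=\mathcal B(R)$ such that the field $Q\cos(t)\cE+\Re(e^{it}B)$ is $C\epsilon'$-admissible and its divergence is the solution $\sigma$ of \eqref{V2}. The map $\mathcal B$ preserves pointwise convergence of sequences that are bounded in $\|\cdot\|_{\mathcal R}$. If $Q=0$ and $\|R\|_{\mathcal N}\le\epsilon'$, then
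\begin{equation}\label{dip}
\big|B+((\mathbf q-i\mathbf p)\cdot\nabla)\cE\big|\lesssim\epsilon'r^{-2-\beta}.
\end{equation}
\end{proposition}

\section{Some preliminary estimates}\label{s3}

\subsection{Time--space integral estimates}
For a ray $\gamma$ we put
\[
r_s:=r(s,\gamma(s)),\qquad\Phi_s:=\Phi(s,\gamma(s)),\qquad d:=\min_{0\le s\le t}r_s,
\]
and
\[
\cD:=\bar t^{\,\beta}d^{-2+\beta}+\bar t^{\,2\beta}d^{-2-\beta}.
\]
The point $(\bar s,\gamma(s))$ moves on a line in $\R^3$ with speed $\lambda$, and $r_s$ is its distance to the origin. Therefore
\begin{equation}\label{geo}
|r_s'|\le\lambda,\qquad\lambda|\tau-s|\le r_s+r_\tau,\qquad|z|\le\lambda d,\qquad r(t,x)\le\bar t\lambda d .
\end{equation}

\begin{lemma}\label{ray}
(i) For an interval $J\subset[0,t]$,
\[
\int_Jr_s^{-q}\,ds\lesssim_q
\begin{cases}\lambda^{-1}(\min_Jr_s)^{1-q},&q>1,\\ \lambda^{-q}|J|^{1-q},&0<q<1.\end{cases}
\]
(ii) For fixed $(t,x)$ and $0<q\ne2$, we have $\int\lambda^{-3}d^{-q}\,dv\lesssim_qr^{-\min(q,2)}$. In particular
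\begin{equation}\label{sphere}
\int\lambda^{-3}\cD\,dv\lesssim\Phi(t,x).
\end{equation}
\end{lemma}

\begin{proof}
If $r_s$ is minimal on $J$ at $s_*$, then $r_s^2\ge r_{s_*}^2+\lambda^2(s-s_*)^2$ on $J$. This gives (i).

The map $v\mapsto(1,v)/\lambda$ carries $\lambda^{-3}dv$ to the area measure on a hemisphere. If $\vartheta$ is the angle between $(1,v)$ and $(\bar t,x)$, then $d\ge\max(1,r\sin\vartheta)$. So the integral in (ii) is at most $2\pi\int_0^\pi\max(1,r\sin\vartheta)^{-q}\sin\vartheta\,d\vartheta$, which gives the claim.
\end{proof}

For $N\in2^{\mathbb Z}$, let
\[
\Theta_N(t,x):=\mathbf 1_{t\ge0}\,N^3\la Nt\ra^{-10}\la Nx\ra^{-10}.
\]
In space-time convolutions, all functions are extended by zero to $t<0$. Note that $\Theta_N*\Theta_N\lesssim\Theta_N$.

\begin{lemma}\label{conv}
(i) If $n>2$, $h,\ell>0$, $0\le q\le n$ and $q\ne2$, then
\[
\int_{\R^2}h^{-2}\la y/h\ra^{-n}(\ell+|x-y|)^{-q}\,dy
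\lesssim_{n,q}(1+h/\ell)^{\max(q-2,0)}(\ell+h+|x|)^{-q}.
\]
(ii) For $c\in\{0,\kappa\}$, we have $\int\lambda^{2+c}m(x-tv,v)\,dv\lesssim r^{-2}(\bar t/r)^{\kappa-c}$.

(iii) Let $\Omega=\bar t^{\,b}r^{-q}(1+N\bar t)^{-c}$, with $|b|\le\kappa$, $q\in\{2-\beta,2+\kappa\}$ and $0\le c\le2$. Then
\[
\Theta_N*\Omega\lesssim\min(1,N\bar t)^{1/2}\,\Omega .
\]
\end{lemma}

\begin{proof}
(i) Let $\varrho=\ell+h+|x|$. The region $\ell+|x-y|\ge\varrho/4$ contributes $O(\varrho^{-q})$. On its complement $h+|y|\ge3\varrho/4$, so the kernel is $O(h^{n-2}\varrho^{-n})$. There the other factor has integral $O(\varrho^{2-q})$ if $q<2$, and $O(\ell^{2-q})$ if $q>2$.

(ii) Let $\varrho=r/\bar t$, $h=\varrho/\bar t$ and $v_*=tx/(1+t^2)$. Completing the square gives $\la x-tv,v\ra\approx\varrho\la(v-v_*)/h\ra$. Also $1+h+|v_*|\approx\varrho$. By (i) with $q=1-c$, the integral is $\lesssim\varrho^{-3-\kappa}h^2\varrho^{-1+c}$.

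(iii) Apply (i) at time $s$, with $h=1/N$ and $\ell=\bar s$. Then use
\[
r(t,x)\lesssim\la N(t-s)\ra(r(s,x)+1/N),\qquad1+N\bar t\lesssim\la N(t-s)\ra(1+N\bar s).
\]
The claim reduces to
\[
\int_0^tN\la N(t-s)\ra^{-5}\bar s^{\,b}\big(1+(N\bar s)^{-\kappa}\big)\,ds\lesssim\bar t^{\,b}\min(1,N\bar t)^{1/2},
\]
which follows by splitting at $\bar s=\bar t/2$.
\end{proof}

\subsection{Kernel estimates}
Let $P_N$ be smooth Littlewood--Paley projections to $|\xi|\approx N$. The bounds below hold equally for slightly wider projections, which we insert without comment when composing operators. Let $p_j$ denote any Fourier multiplier whose symbol is smooth for $\xi\neq0$ and homogeneous of degree $j$.

A tilde denotes the Fourier transform in $x$ and Laplace transform in $t$, with variables $(\zeta,\xi)$. On that side we write $D=\zeta+|\xi|$. The symbol of $1+\mathcal K$ is $1+|\xi|^{-2}k(\zeta/|\xi|,\xi/|\xi|)$.

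\begin{lemma}\label{ker}
The inverse of the symbol of $1+\mathcal K$ is
\begin{equation}\label{fact}
(1+\widetilde\fa)\frac{D^2}{D^2+1},
\end{equation}
where $\fa(t)$ is a family of real convolution operators that vanishes for $t\le0$. The space-time kernels of
\[
p_jP_Ne^{-t|\nabla|},\qquad p_jP_N\fa(t),\qquad p_jP_N(D\fa)(t)
\]
are $O(N^{j-1}\Theta_N)$, $O(N^j\Theta_N)$ and $O(N^{j+1-\beta/2}\Theta_N)$, respectively.
\end{lemma}

\begin{proof}
The first kernel bound follows by scaling and integration by parts. For the others, let $\nu=2-\beta/4$.

\textbf{Step 1: the difference $M-\mu$.} Split $M-\mu$ into pieces supported in $\la v\ra\approx2^i$. The $\gamma$-th derivative of the Fourier transform of such a piece is $O(2^{i(|\gamma|-2)}\la2^i\xi\ra^{-K})$ for every $K$. Summing in $i$ gives
\[
|\partial^\gamma(\widehat M-\widehat\mu)(\xi)|\lesssim_{\gamma,K}|\xi|^{\nu-|\gamma|}\la\xi\ra^{-K}
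\]
if $|\gamma|\ge2$ or $|\xi|\ge1$. The remaining cases follow by integrating from $\xi=0$, using the two vanishing moments in \eqref{H1}.

For $M=\mu$ we have $k=(1+\zeta)^{-2}$. In general put $k_1:=(1+\zeta)^2k-1$. We decompose the integral for $k-(1+\zeta)^{-2}$ dyadically in $s$ and integrate by parts. This gives
\begin{equation}\label{k1}
|\partial_\zeta^i\partial_\theta^lk_1(\zeta,\theta)|\lesssim_{i,l}\la\zeta\ra^{-\nu-i},\qquad\Re\zeta\ge0 .
\end{equation}

\textbf{Step 2: the denominator.} From now on $k$ and $k_1$ are evaluated at $(\zeta/|\xi|,\xi/|\xi|)$. Then \eqref{fact} holds with
\[
\widetilde\fa=-k_1/(D^2+1+k_1).
\]
We claim that $|D^2+1+k_1|\gtrsim|D^2+1|$ for $\Re\zeta\ge0$.

Both factors $|D\pm i|$ are at least $|\xi|$, and one of them is at least $1$. Treating $|D|\le1/2$ separately, we get $|D^2+1|\ge|\xi|/(2|D|)$. Hence
\[
h:=\la\zeta/|\xi|\ra^{-\nu}|D^2+1|^{-1}\lesssim\la\zeta/|\xi|\ra^{1-\nu}.
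\]
By \eqref{k1}, the claim follows when $|\zeta|/|\xi|$ is large. When $|\zeta|/|\xi|$ is bounded, \eqref{H2} and compactness give
\[
|D^2+1+k_1|=|D|^2|\xi|^{-2}\big||\xi|^2+k\big|\gtrsim1+|\xi|^2\gtrsim|D^2+1| .
\]

\textbf{Step 3: inversion.} For fixed $\xi$, the function $\widetilde\fa$ is holomorphic in $\Re\zeta>0$, continuous up to the boundary, and $O(|\zeta|^{-2-\nu})$. So $\fa$ and $D\fa$ vanish for $t\le0$ and are given by Fourier inversion on the line $\zeta=i\omega$.

On this line, for $|\xi|\approx N$, Step 2, \eqref{k1} and $|D\pm i|\ge|\xi|$ give
\[
|(N\partial_{\omega,\xi})^\gamma\widetilde\fa|\lesssim h,\qquad|(N\partial_{\omega,\xi})^\gamma(D\widetilde\fa)|\lesssim|D|h .
\]
After integrating by parts in $(\omega,\xi)$, it suffices to show that $\int h\,d\omega\lesssim N$ and $\int|D|h\,d\omega\lesssim N^{2-\beta/2}$. For $N\ge1$ both integrals are $O(1)$, since $|D^2+1|\gtrsim|D|^2$. For $N\le1$ we use
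\[
|D^2+1|\gtrsim\big(N+\big||\omega|-1\big|\big)\la\omega\ra .
\]
The region $|\omega|\le1/2$ contributes $O(N)$ and $O(N^\nu)$, respectively. The region $|\omega|\ge1/2$ contributes $O(N^\nu\log(2/N))$ to both integrals.
\end{proof}

\section{Estimates for the characteristics}\label{s4}

In this section $E$ is $\epsilon$-admissible, $\epsilon$ is small, and $(t,x,v)$ is fixed. We put
\[
\epsilon_v:=|Q|+\epsilon\lambda^{-1/2}\le2\epsilon .
\]

\subsection{Norms along a ray}
For functions on $[0,t]$ and intervals $J\subset[0,t]$, define
\[
\|h\|_*:=\sup_J\Big|\int_Jh\,ds\Big|,\qquad\|\phi\|_{BV(J)}:=\sup_J|\phi|+\int_J|\phi'|\,ds .
\]
The first is the Alexiewicz norm. Integration by parts gives
\begin{equation}\label{abel}
\Big|\int_Jh\phi\,ds\Big|\le\|h\|_*\|\phi\|_{BV(J)}.
\end{equation}
Since $e^{i(s+\pi)}=-e^{is}$, we also have
\begin{equation}\label{half}
\|e^{is}h\|_*\le\int_0^{(t-\pi)_+}|h(s+\pi)-h(s)|\,ds+\sup_{|J|\le\pi}\int_J|h|\,ds .
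\end{equation}
If $\phi\ge0$ and $\phi^2$ is rational of bounded degree, then $\phi$ has boundedly many intervals of monotonicity, so $\|\phi\|_{BV(J)}\lesssim\sup_J\phi$. This applies to products of integer powers of $r_\tau$, $\bar\tau$ and $\tau-s$.

Let $\cY$ be the space of $\phi\in C^2([0,t])$ with $\phi(t)=\phi'(t)=0$, normed by $\|\phi\|_\cY:=\|r_s\phi''\|_*$. Apply \eqref{abel} on $[s,t]$ with the multipliers $1/r_\tau$ and $(\tau-s)/r_\tau$, and use \eqref{geo}. This gives
\begin{equation}\label{Y1}
|\phi'(s)|\lesssim\frac{\|\phi\|_\cY}{\max(d,\bar s)},\qquad
|\phi(s)|\lesssim\|\phi\|_\cY\min\Big(1,\frac{r_s}{\lambda d}\Big).
\end{equation}
From these bounds and Lemma~\ref{ray}(i) we get, for $2\le q\le3$,
\begin{equation}\label{Y2}
\|\phi/\bar s\|_{BV}\lesssim\|\phi\|_\cY,\qquad\|r_s^{-q}\phi\|_{BV}\lesssim\lambda^{-1}d^{-q}\|\phi\|_\cY .
\end{equation}

\subsection{Oscillatory integral bounds}
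Let $\mathcal H_n$ be the class of functions of $(\bar t,x)$ that are homogeneous of degree $-n$ and smooth on $\{\bar t\ge0\}\setminus\{0\}$. Thus $\bar t^{\,j}\nabla^l\cE\in\mathcal H_{1+l-j}$. Only finitely many such functions will occur.

We call a curve $X=\gamma+Y$ \emph{nearly straight} if $Y$ is Lipschitz, $|Y|\le1$ and $|Y'|\le1/\bar s$. In that case $r(s,X)\approx r_s$.

\begin{lemma}\label{osc}
Let $X$ be nearly straight.

(i) If $a\in\mathcal H_n$, then $\|r_s^na(s,X)\|_{BV}\lesssim1$.

(ii) $\|r_sE(s,X)\|_*+\|r_s\bar s\nabla E(s,X)\|_*\lesssim\epsilon_v$.

(iii) We can write $\nabla E(s,X)=U'+G$, where
\[
U(0)=0,\qquad|U|\lesssim\epsilon r_s^{-2},\qquad\|r_s^{2+\beta}G\|_*\lesssim\epsilon\lambda^{1/2}.
\]

(iv) If $a\in\mathcal H_2$, $\|\Pi\|_{BV}\lesssim1$ and $\phi\in\cY$, then
\[
\Big|\int_0^t\cos(s)\,a(s,X)\,\Pi\,\phi\,ds\Big|+\int_0^t\frac{\Phi_s}{\bar s}|\phi|\,ds
\lesssim\lambda^{-1}\cD\|\phi\|_\cY .
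\]
\end{lemma}

\begin{proof}
(i) The function $r_s^na(s,\gamma)$ is the value of $a$ at the unit vector $(\bar s,\gamma)/r_s$. This vector moves monotonically on an arc of length at most $\pi$. The difference $r_s^n[a(s,X)-a(s,\gamma)]$ is bounded, and its derivative is $O(\lambda r_s^{-2}+r_s^{-1}\bar s^{-1})$, which has bounded integral.

(ii) The term $Q\cos(s)\cE$ contributes $O(|Q|)$, by (i) and \eqref{abel}. Let $h$ be $r_sB(s,X)$ or $r_s\bar s\nabla B(s,X)$. Then $|h|\lesssim\epsilon r_s\Phi_s\le\epsilon r_s^{-1/2}$, so the last term in \eqref{half} is $O(\epsilon\lambda^{-1/2})$.

If $\bar s\ge16\lambda$, the point $(s,X(s))$ moves by at most $\bar s/2$ in time $\pi$. Then \eqref{B1}--\eqref{B2} give
\[
|h(s+\pi)-h(s)|\lesssim\epsilon(\lambda/\bar s)^\alpha r_s\Phi_s .
\]
For smaller $s$ we estimate the two terms separately. By Lemma~\ref{ray}(i), the first term in \eqref{half} is therefore
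\[
\lesssim\epsilon\int_0^t(\lambda/\bar s)^{\alpha/4}\bar s^{\,\beta}r_s^{-1+\beta}\,ds
\lesssim\epsilon\sum_{T=1,2,4,\dots}(\lambda/T)^{\alpha/4}T^{2\beta}\lambda^{-1+\beta}\lesssim\epsilon\lambda^{-1/2}.
\]

(iii) Take $U=Q\sin(s)\nabla\cE(s,X)$. Then
\[
G=-Q\sin(s)(\partial_t+v\cdot\nabla)\nabla\cE-Q\sin(s)(Y'\cdot\nabla)\nabla\cE+\Re(e^{is}\nabla B),
\]
evaluated at $(s,X)$. We multiply by $r_s^{2+\beta}$ and treat the three terms in turn.

By (i), the first term becomes $Q\lambda r_s^{-1+\beta}\sin s$ times a function with bounded $BV$ norm. The set $\{r_s\le\lambda\}$ is an interval of length at most $2$, and there we use Lemma~\ref{ray}(i). On each of the at most two remaining intervals, $r_s$ is monotone and we use \eqref{abel}. Both contributions are $O(\epsilon\lambda^\beta)$.

The second term becomes $O(\epsilon\bar s^{\,-2+\beta})$, which is integrable.

For the third term, let $h=r_s^{2+\beta}\nabla B(s,X)$. Where $r_s\gtrsim\bar s^{\,6/\kappa}$, the second bound in \eqref{B1} gives $|h|\lesssim\epsilon\bar s^{\,-2}$. Where $r_s\lesssim\bar s^{\,6/\kappa}$, we have $r_s^{2+\beta}\Phi_s/\bar s\lesssim\bar s^{\,-1+\kappa}$ by \eqref{par}. Arguing as in (ii), we obtain in all cases
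\[
|h(s)|\lesssim\epsilon\bar s^{\,-1+\kappa},\qquad|h(s+\pi)-h(s)|\lesssim\epsilon(\lambda/\bar s)^{\alpha/4}\bar s^{\,-1+\kappa}.
\]
Since $\kappa<\alpha/4$, \eqref{half} gives $\|e^{is}h\|_*\lesssim\epsilon\lambda^{1/4}$.

(iv) By (i), \eqref{abel} and \eqref{Y2}, the first integral is $\lesssim\lambda^{-1}d^{-2}\|\phi\|_\cY$. By \eqref{Y1}, the second is $\lesssim\lambda^{-1}d^{-2+\beta}\|\phi\|_\cY\int_0^t\bar s^{\,\beta-1}ds$.
\end{proof}

\subsection{Pointwise bounds and the change of variables}
From now on $X=\gamma+Y$ is the characteristic \eqref{ode}, and $H(s):=\nabla E(s,X(s))$.

\begin{lemma}\label{char}
The curve $X$ is nearly straight, and
\begin{equation}\label{c1}
\|Y\|_\cY+\|LY\|_\cY+\|\nabla_xY\|_\cY\lesssim\epsilon_v .
\end{equation}
For fixed $x$ and $s<t$, the map $\Psi(v):=v-Y(s)/(t-s)$ is a $C^1$ diffeomorphism of $\R^2$. It satisfies
\begin{equation}\label{c2}
X(s)=x-(t-s)\Psi(v),\qquad|\Psi(v)-v|+|\nabla_v\Psi(v)-I|\lesssim\epsilon_v/d .
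\end{equation}
\end{lemma}

\begin{proof}
Suppose that $|Y|+\bar s|Y'|\le1$ on $[s_0,t]$. Apply Lemma~\ref{osc}(ii) to $Y|_{[s_0,t]}$, extended by a constant. The proof of \eqref{Y1} then improves the assumed bound to $O(\epsilon)$. By continuity we may take $s_0=0$, and $\|Y\|_\cY\lesssim\epsilon_v$.

Next, suppose that $\phi\in\cY$ solves $\phi''=H\phi+g$. By Lemma~\ref{osc}(ii) and \eqref{Y2},
\[
\|r_sH\phi\|_*\le\|r_s\bar sH\|_*\|\phi/\bar s\|_{BV}\lesssim\epsilon\|\phi\|_\cY .
\]
Hence
\begin{equation}\label{lin}
\|\phi\|_\cY\lesssim\|r_sg\|_* .
\end{equation}
The choices $g=\bar sH$ and $g=H$ give the rest of \eqref{c1}.

At fixed $x$, let $\Xi(\tau):=\nabla_vX(\tau)=-(t-\tau)I+\nabla_vY(\tau)$. Then $\nabla_vY''=H\Xi$. For $\tau\in[s,t]$, Lemma~\ref{osc}(ii) and \eqref{abel} give
\[
|\nabla_vY'(\tau)|\lesssim\epsilon\bar\tau^{\,-2}\|\Xi\|_{BV([s,t])}.
\]
Integrating in $\tau$ and absorbing, we get $\|\Xi\|_{BV([s,t])}\lesssim t-s$. Therefore
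\[
|\nabla_vY(s)|=\Big|\int_s^t(r_\tau\bar\tau H)\,\frac{\tau-s}{r_\tau\bar\tau}\,\Xi\,d\tau\Big|\lesssim\epsilon_v\frac{t-s}d .
\]
Also $|Y(s)|\le(t-s)\sup|Y'|\lesssim\epsilon_v(t-s)/d$. This proves \eqref{c2}. In particular $\Psi$ is the identity plus a contraction, so it is a diffeomorphism.
\end{proof}

\subsection{The top-order estimate}
Fix $0<|\eta|\le1$. For a quantity $u$ depending on $(z,v)$, put
\[
\delta u:=|\eta|^{-\alpha}\big(u(z,v+\eta)-u(z,v)\big).
\]
The rays with parameters $(z,v+\theta\eta)$, $0\le\theta\le1$, have comparable $\lambda$, $r_s$ and $d$. The quotients of their functions $r_s$ have bounded $BV$ norms, so their $\cY$ norms are equivalent as well.

\begin{lemma}\label{top}
Let $K:=\int_0^tH\,LY\,ds$. Then
\[
|\delta LY|\lesssim\epsilon\bar t^{\,2\beta},\qquad
|\delta LY'|\lesssim\epsilon d\,\cD\lesssim\epsilon\bar t^{\,2\beta},\qquad
|K|+|\delta K|\lesssim\epsilon^2\lambda^{-1}\cD .
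\]
\end{lemma}

\begin{proof}
A superscript $\theta$ will denote evaluation at $(z,v+\theta\eta)$. Write $LX=\bar s\Pi$. By \eqref{Y2} and \eqref{c1}, $\|\Pi\|_{BV}\lesssim1$. In particular $|X^1-X|\lesssim\bar s|\eta|$. By \eqref{B1}--\eqref{B2},
\begin{equation}\label{dH}
\delta H=Q\cos(s)\int_0^1\bar s\,\nabla^2\cE(s,X^\theta)\,\Pi^\theta\frac{\eta}{|\eta|^\alpha}\,d\theta+O(\epsilon\Phi_s/\bar s).
\end{equation}
The function $\phi:=\delta LY$ solves $\phi''=H\phi+\bar s(\delta H)\Pi^1$. By \eqref{dH} and Lemma~\ref{osc}(i), the forcing term is $g_1+g_2$, with $\|r_sg_1\|_*\lesssim\epsilon$ and $|g_2|\lesssim\epsilon\Phi_s$. Lemma~\ref{ray}(i) gives $\int_0^tr_s\Phi_s\,ds\lesssim\lambda^{-1/2}\bar t^{\,2\beta}$. So \eqref{lin} yields
\begin{equation}\label{phi}
\|\phi\|_\cY\lesssim\epsilon(1+\lambda^{-1/2}\bar t^{\,2\beta}),
\end{equation}
and the first claim follows.

By Lemma~\ref{osc}(iii), $\int_s^tH\phi=-U(s)\phi(s)-\int_s^tU\phi'+\int_s^tG\phi$. Using \eqref{abel} and \eqref{Y2}, we get
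\begin{equation}\label{Hphi}
\Big|\int_s^tH\phi\Big|\lesssim|U(s)\phi(s)|+\frac{\epsilon}{\lambda d}\sup|\phi'|+\epsilon\lambda^{-1/2}d^{-2-\beta}\|\phi\|_\cY .
\end{equation}
By \eqref{Y1}, the right side is $\lesssim\epsilon d^{-2}\|\phi\|_\cY$. Integrating the equation for $\phi$ once, we obtain the second claim:
\[
|\phi'|\lesssim\epsilon\big(d^{-1}+\bar t^{\,\beta}d^{-1+\beta}+\bar t^{\,2\beta}d^{-2}\big)\lesssim\epsilon d\,\cD .
\]

Finally, $\delta K=\int_0^tH\phi\,ds+\int_0^t(\delta H)LY^1\,ds$. Lemma~\ref{osc}(iv), \eqref{c1} and \eqref{dH} bound both $K$ and the second integral by $C\epsilon^2\lambda^{-1}\cD$. For the first integral there are two cases.

If $\lambda^{-1/2}\bar t^{\,2\beta}\le1$, then $\|\phi\|_\cY\lesssim\epsilon$ and Lemma~\ref{osc}(iv) applies again. Otherwise we use \eqref{Hphi} at $s=0$, where $U$ vanishes. Together with \eqref{phi} and the second claim, this gives
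\[
\Big|\int_0^tH\phi\,ds\Big|\lesssim\epsilon^2\lambda^{-1}\big(\cD+\bar t^{\,2\beta}d^{-2-\beta}\big)\lesssim\epsilon^2\lambda^{-1}\cD .\qedhere
\]
\end{proof}

\section{Estimates for the moments: proof of Proposition \ref{pm}}\label{s5}

We first show that
\begin{equation}\label{Rb}
\|R[b]\|_{1+\alpha}\lesssim[f_0]+\epsilon^2\qquad\text{if }|\nabla^jb|\lesssim\lambda^2\text{ for }0\le j\le3 .
\end{equation}
For any $u(x,v)$ we have $\int u(x+\bar t\eta,v)\,dv=\int u(x+\bar t\eta,v+\eta)\,dv$, and the shift on the right preserves $z$. Consequently
\begin{equation}\label{shift}
\bar t\nabla\int u\,dv=\int Lu\,dv,\qquad
\Big\|\int u\,dv\Big\|_\alpha\lesssim\sup_{t,x,\eta}\frac1\Phi\int(|u|+|\delta u|)\,dv .
\end{equation}
Differentiation under the integral sign is justified below as in \eqref{dom}. We treat the three terms of \eqref{F} in turn.

\subsection{The initial-data component and the term $\Gamma$}
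By Lemmas~\ref{char} and~\ref{top},
\[
|F^0|+|LF^0|+\bar t^{\,-2\beta}|\delta LF^0|\lesssim[f_0]\,m(x-tv,v).
\]
Since $\bar t^{\,2\beta}r^{-2}\le\Phi$, Lemma~\ref{conv}(ii) and \eqref{shift} give
\begin{equation}\label{data}
\Big\|\int bF^0\,dv\Big\|_{\mathcal R}\lesssim[f_0],\qquad\Big|\int bF^0\,dv\Big|\lesssim[f_0]\bar t^{\,\kappa}r^{-2-\kappa}.
\end{equation}

By Taylor's formula, $\Gamma$ is a quadratic form in $W$ whose coefficients, with their derivatives in $(v,W)$, are $O(\lambda^{-5})$. We know that $|W|+|LW|\lesssim\epsilon_v/d$ and $|\delta LW|\lesssim\epsilon d\,\cD$. Hence
\begin{equation}\label{Gam}
|\Gamma|+|L\Gamma|+|\delta L\Gamma|\lesssim\epsilon\epsilon_v\lambda^{-5}\cD .
\end{equation}
By \eqref{sphere} and \eqref{shift}, $\|\int b\Gamma\,dv\|_{1+\alpha}\lesssim\epsilon^2$.

\subsection{The reaction term}
Let $\omega(v)$ be a component of $b\nabla M$, or one of its derivatives of order at most two. Then $|\omega|+|\nabla\omega|\lesssim\lambda^{-2}$. Define
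\[
\cT_\omega\psi(t,x):=\int_0^t\!\!\int\omega(v)\,[\psi(s,X)-\psi(s,\gamma)]\,dv\,ds .
\]
We must show that $\|\cT_\omega E\|_{1+\alpha}\lesssim\epsilon^2$ when $\omega$ is a component of $b\nabla M$.

\textbf{Step 1: the zeroth-order bound.} For fixed $s$, substitute $\Psi(v)$ for $v$ in the term containing $\psi(s,\gamma)$. By \eqref{c2}, the inner integral becomes
\[
\int\psi(s,X)\,[\omega(v)-\omega(\Psi)\det\nabla_v\Psi]\,dv,
\]
and the bracket is $O(\epsilon_v\lambda^{-2}d^{-1})$. Also $\int_0^t\Phi_s\,ds\lesssim\lambda^{-1}d\,\cD$. Therefore
\begin{equation}\label{T0}
|\cT_\omega\psi|\lesssim\|\psi\|_0\int\epsilon_v\lambda^{-3}\cD\,dv\lesssim\epsilon\|\psi\|_0\Phi .
\end{equation}

\textbf{Step 2: the first-order bound and interpolation.} By \eqref{shift},
\begin{equation}\label{T1}
\bar t\nabla\cT_\omega\psi=\cT_{\nabla\omega}\psi+\cT_\omega(\bar t\nabla\psi)+\int\omega\int_0^t\nabla\psi(s,X)\,LY\,ds\,dv .
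\end{equation}
Using \eqref{T0}, Lemma~\ref{osc}(iv) and \eqref{sphere}, we get $\|\cT_\omega\psi\|_1\lesssim\epsilon\|\psi\|_1$.

Given $\eta$, let $\psi^\flat(s)$ be a mollification of $\psi(s)$ at scale $\bar s|\eta|$. Then
\[
\|\psi-\psi^\flat\|_0\lesssim|\eta|^\alpha\|\psi\|_\alpha,\qquad\|\psi^\flat\|_1\lesssim|\eta|^{\alpha-1}\|\psi\|_\alpha .
\]
We estimate the increment of $\cT_\omega(\psi-\psi^\flat)$ by \eqref{T0}, and that of $\cT_\omega\psi^\flat$ by the mean value theorem. This gives
\begin{equation}\label{Ta}
\|\cT_\omega\psi\|_\alpha\lesssim\epsilon\|\psi\|_\alpha .
\end{equation}

\textbf{Step 3: the Coulomb terms.} Let $\psi=\cos(t)a$ with $a\in\mathcal H_1$. Then
\[
\psi(s,X)-\psi(s,\gamma)=\int_0^1\cos(s)\nabla a(s,\gamma+\theta Y)\,Y\,d\theta,
\]
and the curves $\gamma+\theta Y$ are nearly straight. Lemma~\ref{osc}(iv) and \eqref{sphere} give $\|\cT_\omega\psi\|_0\lesssim\epsilon$. They also bound the last term of \eqref{T1}. Since $\bar t\nabla a\in\mathcal H_1$, we conclude that
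\begin{equation}\label{TC}
\|\cT_\omega\psi\|_\alpha\lesssim\|\cT_\omega\psi\|_1\lesssim\epsilon .
\end{equation}

\textbf{Step 4: conclusion.} Both $E$ and $\bar t\nabla E$ have the form $Q\cos(t)a+\psi$, with $a\in\mathcal H_1$ and $\|\psi\|_\alpha\lesssim\epsilon$. So $\|\cT_\omega E\|_0\lesssim\epsilon^2$. Now apply \eqref{T1} to $E$. The first two terms are $O(\epsilon^2)$ in $\|\cdot\|_\alpha$, by \eqref{Ta} and \eqref{TC}. The last term is $\int\omega K\,dv$, and it obeys the same bound by Lemma~\ref{top}, \eqref{shift} and \eqref{sphere}. This proves \eqref{Rb}.

\subsection{Exterior estimates}
Let $\vartheta:=\sup_s(|Y|+|Y'|+|\nabla_xY|)$, so that $\vartheta\le1$. We estimate \eqref{ode} and its $x$-derivative without using oscillation. By Lemma~\ref{ray}(i) and \eqref{geo},
\[
\vartheta\lesssim\epsilon\bar t\int_0^t\frac{ds}{r_s}\lesssim\epsilon\bar t^{\,3/2}(\lambda d)^{-1/2}\lesssim\epsilon\bar t^{\,2}(\lambda r)^{-1/4},
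\]
where $r=r(t,x)$. Moreover,
\[
|\nabla_xW|\lesssim\epsilon\int_0^tr_s^{-2}ds,\qquad|\nabla E(s,X)-\nabla E(s,\gamma)|\lesssim\epsilon\vartheta^\alpha r_s^{-2+\beta}.
\]
Differentiating \eqref{F}, we obtain
\begin{equation}\label{ext}
|\nabla_x(F-F^0)|\lesssim\epsilon\vartheta^\alpha\lambda^{-4}\int_0^tr_s^{-2+\beta}\,ds .
\end{equation}
We integrate in $v$, using Lemma~\ref{conv}(i) with $n=2+\alpha/4$, $h=t-s$ and $\ell=\bar s$:
\[
\Big|\nabla\int b\,(F-F^0)\,dv\Big|\lesssim\epsilon^{1+\alpha}\bar t^{\,3}r^{-2+\beta-\alpha/4}.
\]
This is $\lesssim\epsilon^{1+\alpha}r^{-2-\kappa}$ if $\bar t\le r^{\alpha/20}$. If $\bar t\ge r^{\alpha/20}$, then $\Phi/\bar t\le r^{-2-\kappa}$ and we use \eqref{Rb} instead. Together with \eqref{data}, this gives $\|R[b]\|_{\mathcal R}\lesssim[f_0]+\epsilon^{1+\alpha}$. Finally $\|E\otimes E\|_{\mathcal R}\lesssim\epsilon^2$, directly from \eqref{B1}--\eqref{B2}. This proves the first assertion of Proposition~\ref{pm}.

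\subsection{The neutral case}
Let $Q=0$. Then $|E|\le\epsilon\Phi$, so $\|E\otimes E\|_{\mathcal N}\lesssim\epsilon^2$. Also $|W|\lesssim\epsilon\int_0^t\Phi_s\,ds$, so $|F-F^0|$ is bounded by $\bar t^{\,\beta}$ times the right side of \eqref{ext}. With \eqref{data}, this gives $|R[b]|\lesssim\epsilon\bar t^{\,4}r^{-2-\kappa}$.

It remains to estimate the increment in time. Now $\epsilon_v=\epsilon\lambda^{-1/2}$, so \eqref{Gam} and \eqref{T0} have a spare factor $\lambda^{-1/2}$. Using Lemma~\ref{conv}(ii) with $c=\kappa$ for $F^0$, we get
\begin{equation}\label{spare}
\|R[b]\|_0\lesssim\epsilon\qquad\text{if }|b|+|\nabla b|\lesssim\lambda^{2+\kappa}.
\end{equation}
Fix $t$, and let $b$ be a monomial of degree at most two. Put $\Lambda=\bar t^{\,1/2}$ and $b^\flat=b\chi(v/\Lambda)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. On $[t,t+\pi]$, \eqref{spare} gives
\[
|R[b-b^\flat]|\lesssim\epsilon\Lambda^{-\kappa}\Phi .
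\]
By \eqref{ff}, $|f|\lesssim\epsilon m(x-tv,v)+\epsilon\lambda^{-4}d^{-1}$. So $\int\lambda|f|\,dv\lesssim\epsilon/r$, by Lemmas~\ref{ray}(ii) and~\ref{conv}(ii). We now use \eqref{mom}, and \eqref{Rb} for the symbol $vb^\flat/\Lambda$:
\[
|\partial_tR[b^\flat]|\lesssim\epsilon\Lambda\bar t^{\,-1}\Phi\qquad\text{on }[t,t+\pi].
\]
Thus $|R[b](t+\pi)-R[b](t)|\lesssim\epsilon\bar t^{\,-\kappa/2}\Phi$. This completes the proof of Proposition~\ref{pm}. \qed

\section{Estimates for the field: proof of Proposition \ref{pf}}\label{s6}

By linearity we may take $\epsilon'=1$.

\subsection{Electric field decomposition}
Put
\[
E_0:=\nabla\Delta^{-1}\rho_0,\qquad E_1:=\nabla\Delta^{-1}(|\nabla|\rho_0-\dv j_0),\qquad\mathcal L:=\nabla\Delta^{-1}\mathcal M .
\]
The multiplier $\mathcal L$ is homogeneous of degree one. Take Laplace transforms in \eqref{V2} and use \eqref{fact}. We find that $E=\nabla\Delta^{-1}\sigma$ solves
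\[
(D^2+1)E=\cS^2+\cS^3,\qquad E(0)=E_0,\quad DE(0)=E_1,
\]
where
\[
\cS^2(t):=(D\fa)(t)E_0+\fa(t)E_1,\qquad\cS^3(t):=\mathcal LR(t)+\int_0^t\fa(t-s)\mathcal LR(s)\,ds .
\]
Therefore $E=Q\cos(t)\cE+\Re(e^{it}B)$, with $B=B^1+B^2+B^3$ and
\begin{equation}\label{Bdef}
\begin{split}
B^1&:=e^{-t|\nabla|}(E_0-iE_1)-Q\cE,\\
B^n&:=-i\int_0^te^{-is}e^{-(t-s)|\nabla|}\cS^n(s)\,ds,\qquad n=2,3 .
\end{split}
\end{equation}
These formulas define the curl-free pieces $B_N=P_NB$, and we set $\mathcal B(R):=\sum_NB_N$.

Let $\Omega_N:=\Phi\,(1+N\bar t)^{-1-\alpha}$. We shall prove that, for every $j\ge0$,
\begin{equation}\label{BN}
\begin{gathered}
|\nabla^jB_N|\lesssim_jN^j\min(1,N\bar t)^{\beta/2}\Omega_N,\qquad|\nabla^j\partial_tB_N|\lesssim_jN^{j+1}\Omega_N,\\
|\nabla B_N|\lesssim\min(1,N\bar t)^{1/2}r^{-2-\kappa}.
\end{gathered}
\end{equation}
In each kernel bound of Lemma~\ref{ker}, a factor $\nabla$ or $|\nabla|$ costs $N$. Time derivatives are obtained from $DB^1=0$ and $DB^n=-ie^{-it}\cS^n$.

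\subsection{The terms determined by the data}
The functions $\rho_0$ and $j_0$, their gradients, and the local H\"older seminorms of these gradients are $O(\la x\ra^{-3-\kappa/2})$. Let $N\ge1$. Then $|P_N(\rho_0,j_0)|\lesssim N^{-1-\alpha}\la x\ra^{-3}$, and Lemma~\ref{ker} gives
\begin{equation}\label{hi}
|B_N^1|+|B_N^2|+N^{-1}|P_N\cS^2|\lesssim N^{-1-\alpha}\la Nt\ra^{-10}\la x\ra^{-3}.
\end{equation}

Now let $N\le1$, and put $w_N:=\la Nt\ra^{-10}\la Nx\ra^{-3}$. Suppose that $|\nabla^i\varphi|\le N^i\la Nx\ra^{-10}$ for $i\le2$, and that $|g|\le\la x\ra^{-3-\kappa/2}$. Then
\[
\Big|\varphi*g-\varphi\int g\,dy+\nabla\varphi\cdot\int yg\,dy\Big|\lesssim N^{1+\kappa/2}\la Nx\ra^{-3}.
\]
To see this, use Taylor's formula where $2|y|\le|x|+1/N$, and estimate the three terms separately elsewhere. We apply it to the kernels in $B^1_N$, with $g=\rho_0$ and $g=j_0$. Replacing $e^{-t|\nabla|}$ by $e^{-\bar t|\nabla|}$ in a kernel produces an error with one more factor $N$. Thus
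\begin{equation}\label{lo1}
\big|B_N^1+((\mathbf q-i\mathbf p)\cdot\nabla)P_N\cE\big|\lesssim(|Q|N^2+N^{2+\kappa/2})w_N .
\end{equation}
In particular $|B^1_N|\lesssim N^2w_N$. At $t=0$ this gives
\begin{equation}\label{E01}
|P_NE_0|\lesssim(|Q|N+N^2)\la Nx\ra^{-3},\qquad|P_NE_1|\lesssim N^2\la Nx\ra^{-3}.
\end{equation}
By Lemma~\ref{ker} it follows that
\begin{equation}\label{lo2}
|B_N^1|+|B_N^2|+N^{-1}|P_N\cS^2|\lesssim N^{2-\beta/2}w_N .
\end{equation}
Since $w_N\lesssim(1+Nr)^{-3}(1+N\bar t)^{-2}$, we have
\[
N^{2-\beta/2}w_N\lesssim N^{\beta/2}\Omega_N,\qquad N^{3-\beta/2}w_N\lesssim N^{1/2}r^{-2-\kappa}.
\]
So \eqref{hi} and \eqref{lo2} give \eqref{BN} for $B^1$ and $B^2$.

\subsection{The term determined by the moments}
We have $|P_NR|\lesssim\Omega_N$. For $N\bar t\le1$ this is Lemma~\ref{conv}(i). For $N\bar t\ge1$, write $P_NR$ as a mean-zero kernel convolved with $\nabla R$, and use also
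\[
\bar t\,|\nabla R(t,x-y)-\nabla R(t,x)|\lesssim(|y|/\bar t)^\alpha\big(\Phi(t,x)+\Phi(t,x-y)\big).
\]
Lemmas~\ref{ker} and~\ref{conv}(iii) now give $|P_N\cS^3|\lesssim N\Omega_N$, as well as
\begin{equation}\label{B3}
|B_N^3|\lesssim\Theta_N*\Omega_N,\qquad|B_N^3|\lesssim\Theta_N*|R|,\qquad N|B_N^3|+|\nabla B_N^3|\lesssim\Theta_N*|\nabla R| .
\end{equation}
By Lemma~\ref{conv}(iii), this completes the proof of \eqref{BN}.

\subsection{Summation}
The first line of \eqref{BN} shows that $B\in C^1$ and $|B|+\bar t|\nabla_{t,x}B|\lesssim\Phi$. It also bounds the increment of $\nabla B$ in \eqref{B2} by
\[
C\sum_NN\min(1,N|h|)\Omega_N\lesssim\bar t^{\,-1}(|h|/\bar t)^\alpha\Phi .
\]
Next use the last bound of \eqref{BN} for $N\le r^{1/\alpha}$, and the first bound for larger $N$. This gives
\[
|\nabla B|\lesssim r^{-2-\kappa}\log(2r)+r^{-3+\beta}\lesssim r^{-2-\kappa/2}.
\]
So the field is $C$-admissible. Its divergence belongs to $L^2_x$ and has the same dyadic pieces as $\sigma$, so it equals $\sigma$. The continuity of $\mathcal B$ follows from the second bound in \eqref{B3}, the summable bounds \eqref{BN}, and dominated convergence.

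\subsection{The neutral case}
Let $Q=0$ and $\|R\|_{\mathcal N}\le1$. Summing \eqref{hi} and \eqref{lo1}, we get
\[
\big|B^1+((\mathbf q-i\mathbf p)\cdot\nabla)\cE\big|\lesssim r^{-2-\kappa/2}.
\]

For $B^2$, we integrate by parts in the term containing $E_1$ and use $\fa(0)=0$:
\[
B^2=e^{-it}\fa(t)E_1-\int_0^te^{-is}e^{-(t-s)|\nabla|}(D\fa)(s)(iE_0+E_1)\,ds .
\]
By \eqref{E01} and Lemma~\ref{ker}, $|B_N^2|\lesssim N^{3-\beta/2}w_N$ for $N\le1$. Together with \eqref{hi}, this gives $|B^2|\lesssim r^{-3+\beta/2}$.

For $B^3$, let $N\le1$. Put $h(s):=e^{-(t-s)|\nabla|}P_N\cS^3(s)$, extended by zero to $s<0$. Then
\[
2iB_N^3=\int_0^te^{-is}[h(s)-h(s-\pi)]\,ds+\int_{t-\pi}^te^{-is}h(s)\,ds,
\]
and
\[
h(s)-h(s-\pi)=e^{-(t-s)|\nabla|}P_N\big[\cS^3(s)-\cS^3(s-\pi)+(1-e^{-\pi|\nabla|})\cS^3(s-\pi)\big].
\]
The map $R\mapsto\cS^3$ commutes with time translations, and $|R(s)-R(s-\pi)|\lesssim\bar s^{\,-\kappa/2}\Phi(s)$ for all $s\ge0$. The factor $1-e^{-\pi|\nabla|}$ gains $N$. So Lemma~\ref{conv}(iii) gives
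\[
|B_N^3|\lesssim\big(\bar t^{\,-\kappa/2}\min(1,N\bar t)^{1/2}+N\big)\Phi .
\]
We use this for $N\le\bar t^{\,-1/2}$, and $|B_N^3|\lesssim\Omega_N$ for larger $N$. The result is
\[
|B^3|\lesssim\bar t^{\,-\kappa/3}\Phi .
\]
On the other hand, the last two bounds in \eqref{B3}, used for $N\le1$ and $N\ge1$ respectively, give
\[
|B^3|\lesssim\bar t^{\,5}r^{-2-\kappa}.
\]
Apply the first of these estimates if $\bar t\ge r^{\kappa/10}$, and the second otherwise. Since $3\beta\le\kappa^2/30$, we get $|B^3|\lesssim r^{-2-\beta}$. This proves \eqref{dip} and completes the proof of Proposition~\ref{pf}. \qed

\section{Proof of Theorem \ref{main}}\label{s7}

\textbf{Step 1: uniqueness.} Let $(f^1,E^1)$ and $(f^2,E^2)$ be solutions in the stated class on $[0,T]$. Their flows preserve volume and have bounded derivatives and bounded velocity shifts. Hence $|f^j|+|\nabla_v(M+f^j)|\lesssim_T\lambda^{-4}$. Also $E^j\in L^\infty_tL^4_x$.

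The difference $f^1-f^2$ is the integral of $-(E^1-E^2)\cdot\nabla_v(M+f^2)$ along the flow of $E^1$. Put $J=\int v(f^1-f^2)\,dv$. Since $\lambda^{-2}\in L^{4/3}_v$ and $\lambda^{-1}\in L^4_v$,
\[
\|J(t)\|_{L^4_x}\lesssim\|\lambda^3(f^1-f^2)(t)\|_{L^4_{x,v}}\lesssim_T\int_0^t\|(E^1-E^2)(s)\|_{L^4_x}\,ds .
\]
The continuity equation gives $E^1-E^2=-\nabla\Delta^{-1}\dv\int_0^tJ\,ds$. The operator $\nabla\Delta^{-1}\dv$ is bounded on $L^4$. By Gronwall's inequality, the two solutions coincide.
\medskip

\textbf{Step 2: global existence.} Let $\epsilon=C_1[f_0]$, with $C_1$ large. The amplitudes $B$ of $\epsilon$-admissible fields form a nonempty convex set. By the Arzel\`a--Ascoli theorem, this set is compact for locally uniform convergence.

Consider the map $B\mapsto E\mapsto R\mapsto\mathcal B(R)$. By Propositions~\ref{pm} and~\ref{pf}, it produces a $C([f_0]+\epsilon^{1+\alpha})$-admissible field. So it preserves our set if $C_1\ge2C$ and $\epsilon_0$ is small.

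The map is also continuous. Indeed, if a sequence of amplitudes converges, so do the flows. The moments then converge pointwise by \eqref{dom}. The new amplitudes converge pointwise by Proposition~\ref{pf}, and hence locally uniformly by compactness. The Schauder--Tychonoff theorem gives a fixed point.

At the fixed point, $\sigma=\dv E$ solves \eqref{V2}. By \eqref{V1}, the function $g:=\rho-\dv E$ belongs to $L^\infty_{\rm loc}L^2_x$ and equals $R_0-S$. Hence
\[
D^2g=-\dv(gE),\qquad g(0)=\partial_tg(0)=0 .
\]
Since $(t-s)|\xi|e^{-(t-s)|\xi|}\le1$, we get $\|g(t)\|_{L^2}\le\int_0^t\|E\|_{L^\infty}\|g\|_{L^2}\,ds$. Thus $g=0$, and \eqref{ff} solves \eqref{VP}. The estimate \eqref{m1} is part of admissibility, and \eqref{m2} follows from \eqref{dip}.
\medskip

\textbf{Step 3: modified scattering.} Let $u(t,z,v):=f(t,z+\bar tv,v)$. By \eqref{ff}, \eqref{c1} and \eqref{geo},
\begin{equation}\label{u}
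|u|+|\nabla_{z,v}u|\lesssim\epsilon m(z+v,v)+\epsilon\lambda^{-4}d^{-1}\lesssim\epsilon\lambda^{-3}\la z\ra^{-1}.
\end{equation}
Let $s\le t$. Since $M+f$ is constant on characteristics,
\begin{equation}\label{comp}
u(t,z,v)=u\big(s,z+Y(s)-\bar sY'(s),v+Y'(s)\big)+O(\epsilon\lambda^{-4}/\bar s).
\end{equation}
Here $|Y'(s)|\lesssim\epsilon/\bar s$, and
\[
Y(s)-\bar sY'(s)=\int_s^t\bar\tau E(\tau,X)\,d\tau=O(\epsilon).
\]
By homogeneity, $\bar\tau\cE(\tau,X)=\cE_0(v+(z+Y)/\bar\tau)$. This differs from $\cE_0(v)$ by $O(\la z\ra/\bar s)$ in $BV([s,t])$. Moreover,
\[
\|\bar\tau B(\tau,X)\|_{BV([s,t])}\lesssim\epsilon\bar s^{\,-1+2\beta}+\epsilon\lambda\int_s^tr_\tau^{-2+2\beta}\,d\tau\lesssim\epsilon\bar s^{\,-1+2\beta}.
\]
By \eqref{abel}, it follows that
\begin{equation}\label{drift}
Y(s)-\bar sY'(s)=Q(\sin t-\sin s)\cE_0(v)+O\big(\epsilon\min(1,\la z\ra\bar s^{\,-1+2\beta})\big).
\end{equation}

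Set $u^\sharp(t,z,v):=u(t,z-Q\sin(t)\cE_0(v),v)$. Then \eqref{u}--\eqref{drift} give
\[
\lambda^3|u^\sharp(t,z,v)-u^\sharp(s,z,v)|\lesssim\epsilon\bar s^{\,-1+2\beta}.
\]
So $u^\sharp(t)$ has a limit $u^\sharp_\infty$. The estimate \eqref{m3} holds with $f_\infty(x,v):=u^\sharp_\infty(x-v,v)$. By \eqref{u}, $f_\infty$ is Lipschitz, and $f_\infty(x,v)\to0$ as $|x|\to\infty$ for each $v$.
\medskip

\textbf{Step 4: necessity of the correction.} Let $Q\ne0$. We first show that $f_\infty\not\equiv0$. Take $t\ge1$, $|v|\ge2$ and $x=tv$, so that $\gamma(s)=sv$.

On $[1,t]$ we have $r_s\ge\lambda$. So Lemma~\ref{osc}(ii) and \eqref{abel} give $|\int_1^tE(s,X)\,ds|\lesssim\epsilon/\lambda$. On $[0,1]$ we have $E(s,X)=Q\cos(s)\cE(s,sv)+O(\epsilon r_s^{-2+\beta})$, and the error has integral $O(\epsilon/\lambda)$. Therefore
\[
v\cdot W=-QA(v)+O(\epsilon),\qquad A(v):=\int_0^1\frac{s|v|^2\cos s}{2\pi r_s(r_s+\bar s)}\,ds\gtrsim\log|v| .
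\]
By \eqref{H1}, $\nabla M=-\frac3{2\pi}\lambda^{-5}v+O(\lambda^{-5})$. Insert this in \eqref{ff} and let $t\to\infty$ through multiples of $\pi$. We obtain
\[
f_\infty(0,v)=\lambda^{-5}\Big(\frac3{2\pi}QA(v)+O(\epsilon)\Big),
\]
which is nonzero for large $|v|$.

Suppose now that $f(t,x+tv,v)$ converges in distributions. By \eqref{m3}, the function $f_\infty(x+c\,\cE_0(v),v)$ does not depend on $c\in[-|Q|,|Q|]$. For $v\ne0$ we have $\cE_0(v)\neq0$, so $f_\infty(\cdot,v)$ is constant on all lines in that direction. It tends to zero at infinity, so it vanishes. This is a contradiction, and Theorem~\ref{main} is proved. \qed

\begin{remark}[Higher derivatives]\label{higher}
Let $Q=0$, and put $E^{reg}:=\sum_{N>1}P_NE$ and $E^{\cos}-iE^{\sin}:=\sum_{N\le1}B_N$. Then $E=E^{reg}+\cos(t)E^{\cos}+\sin(t)E^{\sin}$, which is the form of decomposition used in \cite{IN}. By \eqref{fact},
\[
\widetilde\rho=(1+\widetilde\fa)\big(1-(D^2+1)^{-1}\big)\widetilde R_0 .
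\]
So Lemmas~\ref{ker} and~\ref{conv}(iii) give $|P_N\rho|\lesssim[f_0]\Omega_N$ for $N>1$. Summing this bound and \eqref{BN}, we get, for $*\in\{\cos,\sin\}$,
\begin{gather*}
|\nabla_{t,x}E^*|\lesssim[f_0]\bar t^{\,-1}\Phi,\\
\sum_{n=0}^2|\nabla^nE^{reg}|+\sum_{n=1}^2|\nabla^n\nabla_{t,x}E^*|\lesssim[f_0]\bar t^{\,-1-\alpha}\Phi .
\end{gather*}
With $\alpha=0.99$, these bounds improve every derivative bound of \cite[Theorem 1.1]{IN} in $L^\infty_x$, and pointwise for $|x|\le\bar t^{\,1000}$. At fixed time, the spatial weight in \cite{IN} is slightly stronger than $\Phi$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BMM1} J. Bedrossian, N. Masmoudi, and C. Mouhot, \emph{Landau damping in finite regularity for unconfined systems with screened interactions}, Comm. Pure Appl. Math. 71 (2018), 537--576.

\bibitem{BMM2} J. Bedrossian, N. Masmoudi, and C. Mouhot, \emph{Linearized wave-damping structure of Vlasov--Poisson in $\R^3$}, SIAM J. Math. Anal. 54 (2022), 4379--4406.

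\bibitem{HNR1} D. Han-Kwan, T. T. Nguyen, and F. Rousset, \emph{Asymptotic stability of equilibria for screened Vlasov--Poisson systems via pointwise dispersive estimates}, Ann. PDE 7 (2021), Paper No. 18.

\bibitem{HNR2} D. Han-Kwan, T. T. Nguyen, and F. Rousset, \emph{On the linearized Vlasov--Poisson system on the whole space around stable homogeneous equilibria}, Comm. Math. Phys. 387 (2021), 1405--1440.

\bibitem{HNX1} L. Huang, Q.-H. Nguyen, and Y. Xu, \emph{Sharp estimates for screened Vlasov--Poisson system around Penrose-stable equilibria in $\R^d$, $d\ge3$}, arXiv:2205.10261.

\bibitem{HNX2} L. Huang, Q.-H. Nguyen, and Y. Xu, \emph{Nonlinear Landau damping for the 2d Vlasov--Poisson system with massless electrons around Penrose-stable equilibria}, arXiv:2206.11744.

\bibitem{IN} A. D. Ionescu and Q.-H. Nguyen, \emph{Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D}, arXiv:2609.28251.

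\bibitem{IPWW1} A. D. Ionescu, B. Pausader, X. Wang, and K. Widmayer, \emph{Nonlinear Landau damping for the Vlasov--Poisson system in $\R^3$: the Poisson equilibrium}, Ann. PDE 10 (2024), Paper No. 2.

\bibitem{IPWW2} A. D. Ionescu, B. Pausader, X. Wang, and K. Widmayer, \emph{On the stability of homogeneous equilibria in the Vlasov--Poisson system on $\R^3$}, Class. Quantum Grav. 40 (2023), 185007.

\bibitem{LNX} H. Li, Q.-H. Nguyen, and Z. Xue, \emph{Pointwise wave--damping for linearized Vlasov--Poisson: compactly supported radial equilibria and relativistic applications}, arXiv:2610.26600.

\bibitem{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011), 29--201.

\bibitem{NWZ} Q.-H. Nguyen, D. Wei, and Z. Zhang, \emph{A new proof of nonlinear Landau damping for the 3D Vlasov--Poisson system near Poisson equilibrium}, arXiv:2411.18408.

\bibitem{Pe} O. Penrose, \emph{Electrostatic instabilities of a uniform non-Maxwellian plasma}, Phys. Fluids 3 (1960), 258--265.

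\end{thebibliography}

\end{document}
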